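\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\usepackage{thm-restate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newenvironment{proofclaim}{\noindent{\it Proof of claim. }}{\hfill$\triangle$\par\vspace{2ex}}

\newcommand{\DF}[1]{{\bf #1\/}}
\newcommand{\set}[2]{\{#1 \;|\; #2\}}
\newcommand{\sm}{\setminus}
\newcommand{\de}{\delta}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{{\cal R}}
\newcommand{\cD}{{\cal D}}
\newcommand{\Ex}{\mathbb{E}}
\let\leq\leqslant
\let\geq\geqslant
\numberwithin{equation}{section}
\setlist[enumerate]{label={\rm(\alph*)}}

\begin{document}
\title{\bf The Bermond--Thomassen conjecture holds for large $k$}
\author{Claude}
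\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Bermond and Thomassen conjectured in 1981 that every digraph of minimum out-degree at least $2k-1$ contains $k$ disjoint directed cycles. Equivalently, such a digraph can be partitioned into $k$ parts of positive minimum out-degree. The conjecture is known for $k\leq 3$, and Bang-Jensen, Wang, and Wang recently showed that minimum out-degree $2k+o(k)$ suffices. We prove the conjecture for every sufficiently large $k$. The proof combines a stability theorem for cycles in vertex-weighted digraphs with an exact augmentation argument. As a consequence, we obtain a sharp bound for generalized DP-colorings of digraphs without $k$ disjoint cycles.
\end{abstract}

\section{Introduction}

This paper deals with vertex partitions of digraphs under degree constraints. Brooks-type theorems, such as those of Picasarri-Arrieta and Stiebitz \cite{PS}, tell us when a digraph of small degree splits into $k$ acyclic parts. We ask when a digraph of large out-degree splits into $k$ parts none of which is acyclic. For all large $k$ we confirm the answer conjectured by Bermond and Thomassen \cite{BT}: minimum out-degree $2k-1$ is enough.

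Section~\ref{sect:prelim} collects notation and tools, and reviews earlier work. In Section~\ref{sect:main} we bound the order of a smallest counterexample, state the main result, Theorem~\ref{thm:main}, and derive some consequences. Section~\ref{sect:frames} describes the digraphs that have few disjoint cycles compared with their out-degree; its central result is Theorem~\ref{thm:stability}. The main result is proved in Section~\ref{sect:proof}, and Section~\ref{sect:concluding} comments on the proof and on what it leaves open.

\section{Preliminaries}
\label{sect:prelim}

For integers $a$ and $b$, we write $[a,b]$ for the set of integers from $a$ to $b$. For a real function $\mu$ and a finite set $X$, we put $\mu(X)=\sum_{x\in X}\mu(x)$.

\subsection{Digraphs}

Digraphs are finite and have neither loops nor parallel arcs; digons are allowed. Paths and cycles are directed, a path may consist of one vertex, and \DF{disjoint} means vertex-disjoint. A vertex $u$ \DF{dominates} $v$ if $uv$ is an arc, and it \DF{misses} $v$ otherwise. In particular, every vertex misses itself. We write $N^+(v)$ and $N^-(v)$ for the out- and in-neighborhood of $v$, and $\de^+(D)$ for the minimum out-degree of $D$, which is $0$ for the empty digraph. A nonempty digraph is \DF{$q$-out-regular} if all its out-degrees equal $q$. A path \DF{runs in} a set $Y$ if all its vertices, except possibly the first, belong to $Y$.

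Besides the theorems of Menger, Tur\'an, and Dirac, we use the following result. Any linear bound would serve equally well.

\begin{theorem}[Buci\'c \cite{Bucic}]
\label{thm:bucic}
Every digraph $D$ with $\de^+(D)\geq 18m$ has $m$ disjoint cycles.
\end{theorem}

\begin{proposition}
\label{prop:order}
Let $H$ be a digraph, $J\subseteq V(H)$, and $t\geq 0$. Suppose that no subdigraph of $H[J]$ has minimum out-degree greater than $t$. Then there is an acyclic set $F$ of arcs, all ending in $J$, such that each vertex of $H$ is the tail of at most $t$ arcs that end in $J$ and are not in $F$.
\end{proposition}
\begin{proof}
Enumerate $J$ as $v_1,v_2,\ldots$ so that each $v_i$ dominates at most $t$ later vertices. Let $F$ consist of all arcs $v_iv_j$ with $j<i$ and all arcs from $V(H)\sm J$ to $J$.
\end{proof}

\subsection{Random sets}

In this subsection and in Sections~\ref{sect:frames} and~\ref{sect:proof}, the integer $k$ is sufficiently large,
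$$d=2k-1, \qquad L=\lceil \ln^2 d\rceil,$$
and every digraph has at most $d^3$ vertices. An event holds \DF{with high probability} (whp) if it fails with probability at most $e^{-cL}$ for an absolute constant $c>0$. Thus any $d^{O(1)}$ events of this kind hold simultaneously whp.

Let $X$ be a sum of independent random variables with values between $0$ and $1$. For $m\geq \Ex X$ and $0<\zeta\leq 1$, the Chernoff--Bernstein inequality gives
\begin{equation}
\label{eq:chernoff}
\mathbb{P}(|X-\Ex X|>\zeta m)\leq 2e^{-\zeta^2m/3}.
\end{equation}
Hence whp $X\leq 2\,\Ex X+L$, and if $\Ex X\geq L/2$, then whp $X\geq \Ex X/2$.

Given a number or a function $\rho$, a \DF{$\rho$-random} subset of a finite set contains each element $v$ independently with probability $\rho(v)$. We often use the following facts without mention.

\begin{proposition}
\label{prop:random}
The following statements hold.
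\begin{enumerate}
\item If $\rho=\rho_1+\cdots+\rho_m\leq 1$ pointwise, then there are pairwise disjoint random sets $Y_1,\ldots,Y_m$ such that $Y_i$ is $\rho_i$-random and their union is $\rho$-random.
\item If $m\rho\leq 1$, then an increasing property is at least as likely for an $m\rho$-random set as for the union of $m$ independent $\rho$-random sets. In particular, if $L\rho\leq1$ and a $\rho$-random set has the property with probability at least $1/20$, then an $L\rho$-random set has it whp.
\end{enumerate}
\end{proposition}
\begin{proof}
For (a), put each $v$ independently into at most one set, choosing $Y_i$ with probability $\rho_i(v)$. For (b), note that $1-(1-\rho)^m\leq m\rho$.
\end{proof}

\subsection{Partitions of digraphs versus partitions of graphs}

Stiebitz \cite{Stiebitz} proved that a graph of minimum degree at least $s+t+1$ can be partitioned into two parts of minimum degree at least $s$ and $t$, respectively. By iteration, minimum degree $2k-1$ yields $k$ parts of positive minimum degree. For out-degrees in digraphs, Stiebitz's bound fails in general; see \cite{CPS} for an account. The conjecture of Bermond and Thomassen \cite{BT} says that the consequence for $k$ parts survives. In its usual form it reads $f(k)=2k-1$, where $f(k)$ is the least integer such that every digraph $D$ with $\de^+(D)\geq f(k)$ has $k$ disjoint cycles. The bidirected complete graph on $2k-1$ vertices shows that $f(k)\geq 2k-1$.

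In 1983, Thomassen \cite{Thomassen} proved that $f(k)$ is finite and that $f(2)=3$. Lichiardopol, P\'or, and Sereni \cite{LPS} proved that $f(3)=5$, and Bang-Jensen, Bessy, and Thomass\'e \cite{BBT} settled the conjecture for tournaments. The first linear bound, $f(k)\leq 64k$, is due to Alon \cite{Alon}; Buci\'c \cite{Bucic} improved it to $18k$. In 2026, Bessy, Muis, Sereni, Steiner, and Wiederrecht \cite{BMSSW} reached the bound $2k-1$ for a relaxation in which one arc of each cycle may be reversed. The result closest to ours is the theorem of Bang-Jensen, Wang, and Wang \cite{BWW} that $f(k)\leq 2k+o(k)$.

\section{Criticality and main results}
\label{sect:main}

Let $k\geq 2$ and $d=2k-1$. A \DF{critical counterexample} for $k$ is a $d$-out-regular digraph without $k$ disjoint cycles whose order is minimum. Since surplus arcs can be deleted, one exists whenever $f(k)>2k-1$. The following argument is due to Thomassen \cite{Thomassen} and Alon \cite{Alon}.

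\begin{proposition}
\label{prop:critical}
A critical counterexample $D$ for $k$ has at most $d^3$ vertices.
\end{proposition}
\begin{proof}
Every vertex has an in-neighbor, for otherwise it could be deleted. For $v\in V(D)$, let $A_v=N^-(v)\cup\{v\}$. Suppose that some $u\in N^-(v)$ has no in-neighbor in $A_v$. Delete $u$ and replace every arc $wu$ by $wv$. The new digraph is smaller and $d$-out-regular, so it has $k$ disjoint cycles. These use at most one new arc, and hence yield $k$ disjoint cycles of $D$, a contradiction.

Thus $D[A_v]$ has positive minimum in-degree and contains a cycle. Each vertex lies in $d+1$ of the sets $A_v$, so their intersection graph has average degree at most $d(d+1)$. By Tur\'an's theorem, at least $|V(D)|/(d^2+d+1)$ of them are pairwise disjoint. Therefore $|V(D)|<k(d^2+d+1)\leq d^3$.
\end{proof}

Our main result is that only finitely many $k$ admit a counterexample.

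\begin{restatable}{theorem}{theoremmain}
\label{thm:main}
There is an integer $k_0$ such that, for every $k\geq k_0$, every digraph of minimum out-degree at least $2k-1$ contains $k$ disjoint cycles.
\end{restatable}

The proof is given in Section~\ref{sect:proof} and has three steps. First, a counterexample has a set $K$ of almost $2k$ vertices that can be paired up, each pair spanning its own cycle. Second, $K$ can be modified until $r=2k-|K|$ is bounded by a power of $\ln k$. Third, we find $r$ cycles that cost only one vertex of $K$ each. Pairing up the rest of $K$ then gives $r+(|K|-r)/2=k$ cycles. We now turn to two consequences.

\begin{corollary}
Let $k\geq k_0$. Every digraph $D$ with $\de^+(D)\geq 2k-1$ has a vertex partition into $k$ sets, each inducing a digraph of positive minimum out-degree.
\end{corollary}
\begin{proof}
Start with the vertex sets of $k$ disjoint cycles. As long as an unassigned vertex has an out-neighbor in one of the sets, add it to that set. The remaining vertices have all their out-neighbors among themselves, and we add them to the first set.
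\end{proof}

The second consequence uses the terminology of \cite{PS}. A \DF{reliable} property $\cD$ is a nontrivial class of digraphs closed under isomorphisms, induced subdigraphs, and disjoint unions. The numbers $d^+(\cD)$ and $d^-(\cD)$ are the least out-degree and in-degree occurring in a minimal digraph outside $\cD$.

\begin{corollary}
Let $k\geq k_0$, and let $\cD$ be a reliable property with $d^+(\cD),d^-(\cD)\geq 1$. If $D$ does not have $k$ disjoint cycles, then its $\cD$-DP-dichromatic number is at most $\lfloor (2k-2)/d^+(\cD)\rfloor+1$.
\end{corollary}
\begin{proof}
If this number is $j+1$, then $D$ has a subdigraph $D'$ with $\de^+(D')\geq j\,d^+(\cD)$, by \cite[Proposition~3.1 and Corollary~3.7(a)]{PS}. Theorem~\ref{thm:main} gives $\de^+(D')\leq 2k-2$.
\end{proof}

When $\cD$ is the class of strictly $m$-degenerate digraphs, the bidirected complete graph on $2k-1$ vertices attains this bound.

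\section{Weighted cycles and frames}
\label{sect:frames}

\subsection{Cycles in weighted digraphs}

By linear programming duality, the first part of the next lemma is a bound on fractional cycle packings. Such packings also appear in \cite{BWW}, and we claim no novelty for this part. The ball-growing argument is in the spirit of Seymour \cite{Seymour} and Shen \cite{Shen}. What we need is the stability statement in the second part.

\begin{lemma}
\label{lem:weights}
Let $H$ be a digraph with $\de^+(H)\geq q>0$. Let each vertex $v$ have a weight $0\leq \mu(v)\leq 1$ such that every cycle has weight at least $2$, and let $M=\mu(V(H))$. Then the following statements hold.
\begin{enumerate}
\item $M\geq q$.
\item If $0<\theta\leq 1/2$ and $M-q\leq \theta^5M$, then the vertices of weight at most $1-\theta$ have total weight at most $10\theta M$.
\end{enumerate}
\end{lemma}
\begin{proof}
We prove (a) by induction on the order of $H$. For $u\neq v$, let $a(u,v)$ be the least value of $\mu(V(P)\sm\{u\})$ over all paths $P$ from $u$ to $v$. Put $a(u,v)=\infty$ if there is no such path or if $u=v$. A closed walk contains a cycle, so $a(u,v)+a(v,u)\geq 2$. For a vertex $u$ and a real number $0\leq s<1$, let
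$$B_s=\set{v}{a(u,v)\leq s} \quad\mbox{and}\quad S_s=\set{v}{a(u,v)-\mu(v)\leq s<a(u,v)}.$$
No vertex of $B_s$ dominates $u$, since $s+\mu(u)<2$. Hence all out-neighbors of the vertices of $B_s\cup\{u\}$ lie in $B_s\cup S_s$. If $|S_s|<q$, then $B_s$ is nonempty and $\de^+(H[B_s])\geq q-|S_s|$, so the induction hypothesis applies. In all cases
\begin{equation}
\label{eq:ball}
q\leq \mu(B_s)+|S_s|.
\end{equation}
Integrating over $0\leq s<1$ gives $q\leq \sum_v\mu(v)g(u,v)$, where, with $a=a(u,v)$,
$$g(u,v)=\begin{cases} 2-a & \mbox{if } a\leq 1,\\ 1-(a-1)/\mu(v) & \mbox{if } 1<a<1+\mu(v),\\ 0 & \mbox{otherwise.}\end{cases}$$
As $g(u,v)\leq\max\{0,2-a(u,v)\}$, the number $e(u,v)=2-g(u,v)-g(v,u)$ is nonnegative. Multiplying the integrated inequality by $\mu(u)$ and summing over $u$, we obtain
\begin{equation}
\label{eq:slack}
0\leq \sum_{u,v}\mu(u)\mu(v)e(u,v)\leq 2M(M-q).
\end{equation}
Since $H$ has a cycle, $M>0$. This proves (a).

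For (b), let $J$ be the set of vertices of weight at most $1-\theta$, and let $m=\mu(J)$. For $u\in J$, let $Q_u=\set{v}{\theta/4<a(u,v)\leq 1-\theta/2}$. If $v\in Q_u$ and $a(u,v)=1-x$, then $g(u,v)=1+x$ and $a(v,u)\geq 1+x$. As $\mu(u)\leq 1-\theta$, it follows that $g(v,u)\leq \max\{0,1-x-\theta x\}$. Thus $e(u,v)\geq\min\{1-x,\theta x\}\geq\theta^2/2$, and \eqref{eq:slack} yields
\begin{equation}
\label{eq:middle}
\sum_{u\in J}\mu(u)\mu(Q_u)\leq 4\theta^3M^2.
\end{equation}
Now fix $u\in J$ and average \eqref{eq:ball} over $\theta/4\leq s\leq \theta/2$. There are at most $(M-m)/(1-\theta)\leq M-m+2\theta M$ vertices outside $J$, and each contributes at most $1$. A vertex $v\in J\cap S_s$ belongs to $Q_u$, and it lies in $S_s$ only for an interval of length $\mu(v)$. Therefore
$$q\leq M-m+2\theta M+\mu(\set{v\in J}{a(u,v)<1})+\frac{4}{\theta}\mu(Q_u).$$
Multiply by $\mu(u)$ and sum over $u\in J$. At most one of $a(u,v)$ and $a(v,u)$ is smaller than $1$, so \eqref{eq:middle} gives
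$$qm\leq (M-m+2\theta M)m+m^2/2+16\theta^2M^2.$$
Hence $m^2/2\leq 3\theta Mm+16\theta^2M^2$, which implies $m\leq 10\theta M$. This proves (b).
\end{proof}

\subsection{Frames}

Let $H$ be a $q$-out-regular digraph and let $t\geq 2L$ be a real number. A \DF{$t$-frame} of $H$ is a pair $(K,F)$ satisfying the following conditions:
\begin{enumerate}[label={(F\arabic*)}]
\item $K$ is a set of at most $q+t$ vertices, called \DF{anchors}.
\item $F$ is an acyclic set of arcs, none of which ends in $K$.
\item Each vertex is the tail of at most $t$ arcs that neither belong to $F$ nor end in $K$.
\end{enumerate}
An \DF{$F$-path} is a path whose arcs belong to $F$. An \DF{$s$-terminal} is a vertex that is the tail of at most $s$ arcs of $F$. By (F1) and (F3),
\begin{equation}
\label{eq:terminal}
\mbox{an $s$-terminal misses at most $s+2t$ anchors.}
\end{equation}
There is a $0$-terminal by (F2), so $|K|\geq q-t$. Suppose that every vertex other than the $s$-terminals is the tail of an arc of $F$ ending in a set $Y$. Then, again by (F2), every vertex has an $F$-path to an $s$-terminal that runs in $Y$.

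A set $Y$ \DF{links} a vertex $v$ to an anchor $x$ if some $F$-path from $v$ to an in-neighbor of $x$ runs in $Y$. An anchor $x$ is \DF{looped} if a $(2L/t)$-random set links $x$ to $x$ with probability at least $1/20$.

\begin{theorem}
\label{thm:stability}
Let $0<\tau\leq 1/L$, and let $H$ be a $q$-out-regular digraph with $q\geq\tau^{-400}$. Then $H$ has at least $(1+\tau^{48})q/2$ disjoint cycles, or $H$ has a $\tau q$-frame without looped anchors.
\end{theorem}
\begin{proof}
Let $V=V(H)$, $\theta=\tau^3$, $\xi=\tau^{16}$, $\zeta=\tau^{48}$, $b=\zeta^{-4}$, and $\eta=\zeta^5$. Note that $\eta^{-1}\ln|V|\leq\zeta^{-6}\leq\zeta^2q$. Call a vertex set or a cycle \DF{thin} if it has at most $b$ vertices in each out-neighborhood.

We select disjoint thin cycles one at a time by the standard method of exponential weights. At a given moment, let $X$ be the set of vertices on the selected cycles, and define
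$$\ell(v)=|N^+(v)\cap X|,\quad \Phi=\frac1\eta\ln\sum_{v\in V}e^{\eta\ell(v)},\quad y(v)=e^{\eta(\ell(v)-\Phi)},\quad w(u)=y(N^-(u)).$$
Then $y$ is a probability distribution, $0\leq w(u)\leq 1$, and $w(V)=q$. Initially $\Phi\leq\zeta^2q$. We continue as long as $q'=q-\Phi$ is at least $\zeta q$. Every vertex has at least $q'$ out-neighbors outside $X$. The entropy of $y$ equals $\eta(\Phi-\sum_v y(v)\ell(v))$ and is at most $\ln|V|$, so
$$w(V\sm X)=q-\sum_v y(v)\ell(v)\leq q'+\zeta^2q\leq(1+\zeta)q'.$$
Let $\rho=b/(2q)$ and let $U$ be a $\rho$-random subset of $V\sm X$. As $\zeta^2\rho q'\geq L/2$, it follows from \eqref{eq:chernoff} that whp
\begin{equation}
\label{eq:sample}
U \mbox{ is thin},\qquad \de^+(H[U])\geq(1-\zeta)\rho q',\qquad w(U)\leq(1+\zeta)^2\rho q'.
\end{equation}
In particular, $H-X$ has a thin cycle. We select one, say $C$, for which $\gamma=w(V(C))$ is minimum. If $\gamma\geq 2$, then Lemma~\ref{lem:weights}(a), applied to $H[U]$ with weights $2w/\gamma$, gives $\gamma\leq 2(1+\zeta)^2/(1-\zeta)$. So in any case $\gamma\leq 2+7\zeta$. Since $e^x\leq 1+(1+\zeta)x$ for $0\leq x\leq\eta b=\zeta$, selecting $C$ increases $\Phi$ by
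$$\frac1\eta\ln\sum_v y(v)e^{\eta|N^+(v)\cap V(C)|}\leq(1+\zeta)\gamma\leq 2+10\zeta.$$

\smallskip
{\bf Case 1:} {\it $\gamma\leq 2-\xi$ in every step that starts with $\Phi\leq\xi q$.}

Each of these steps increases $\Phi$ by at most $2-\xi/2$, so there are at least $\xi q/3$ of them. If $j$ cycles are selected altogether, then $(1-2\zeta)q\leq(2+10\zeta)j-\xi^2q/6$. As $\zeta=\xi^3$, we obtain $j\geq(1+\zeta)q/2$, and we are done.

\smallskip
{\bf Case 2:} {\it At some moment, $\Phi\leq\xi q$ and $\gamma>2-\xi$.}

Fix this moment, and let $\mu=\min\{1,w/(1-\xi)\}$. Every thin cycle of $H-X$ has $\mu$-weight at least $2$. This is clear if it has no vertex, or at least two vertices, with $\mu=1$. If it has exactly one, then its other vertices have total $w$-weight greater than $1-\xi$, which suffices. Let
$$K=\set{v\in V\sm X}{\mu(v)>1-\theta}\quad\mbox{and}\quad J=V\sm(X\cup K).$$
As $w(V)=q$, we have $|K|\leq(1+3\theta)q$. Let $Q$ be a subdigraph of $H[J]$ with $c=\de^+(Q)$ maximum. By \eqref{eq:chernoff}, we can choose $U$ satisfying \eqref{eq:sample} as well as
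$$\mu(U\cap J)\geq\rho(\mu(J)-\theta q)\quad\mbox{and}\quad \de^+(H[U\cap V(Q)])\geq\rho(c-\theta q).$$
By \eqref{eq:sample}, $\de^+(H[U])\geq(1-2\xi)\mu(U)\geq(1-\theta^5)\mu(U)$. So Lemma~\ref{lem:weights}(b) gives $\mu(U\cap J)\leq 10\theta\mu(U)\leq 11\theta\rho q$. Consequently $\mu(J)\leq 12\theta q$ and, by Lemma~\ref{lem:weights}(a), $c\leq 12\theta q$. Let $F$ be given by Proposition~\ref{prop:order} for $J$. Every vertex has at most $\xi q$ out-neighbors in $X$, so $(K,F)$ is a $t$-frame for $t=\tau q$.

Finally, let $x\in K$ and let $Y$ be a $(2L/t)$-random set. Whp $Y\cup\{x\}$ is thin, and $\Ex\,\mu(Y\cap J)\leq 24L\tau^2\leq 24/L$. So with probability greater than $19/20$, the set $Y\cup\{x\}$ is thin and $\mu(Y\cap J)<1$. In that event $Y$ does not link $x$ to $x$, since this would give a thin cycle of $H-X$ of $\mu$-weight less than $2$. Hence $x$ is not looped.
\end{proof}

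Anchors that are not looped interfere little with each other. To make this precise, let the \DF{territory} $T_x$ of an anchor $x$ of a $t$-frame be the set of all vertices $v$ such that an $(L/t)$-random set links $v$ to $x$ with probability less than $1/2$.

\begin{proposition}
\label{prop:territory}
Let $(K,F)$ be a $t$-frame of $H$, let $s\geq t$, and let $S$ be a set of at most $s/2$ vertices. Then the following statements hold.
\begin{enumerate}
\item If $Y$ is an $(L/s)$-random subset of $V(H)\sm S$, then whp every vertex has an $F$-path to an $s$-terminal that runs in $Y$.
\item Every vertex lies in the territories of at most $7t$ anchors.
\item If $x\in K$ is not looped and $Y$ is an $(L/s)$-random subset of $T_x\sm S$, then with probability at least $4/5$ some $F$-path from $x$ to an $s$-terminal runs in $Y$.
\end{enumerate}
\end{proposition}
\begin{proof}
A vertex that is not an $s$-terminal is the tail of at least $s/2$ arcs of $F$ ending outside $S$. The probability that none of them ends in $Y$ is at most $e^{-L/2}$. This proves (a).

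By (a) and \eqref{eq:terminal}, the expected number of anchors to which an $(L/t)$-random set fails to link a given vertex is at most $3t+1$. This implies (b).

For (c), let $Y'$ be an $(L/s)$-random subset of $V(H)\sm S$. Let $\pi$ be the probability that some $F$-path from $x$ running in $Y'$ ends at a vertex $v\notin T_x$. In that event, an independent $(L/t)$-random set links $v$ to $x$ with probability at least $1/2$, and then the union of the two sets links $x$ to $x$. As $x$ is not looped, $\pi<1/10$. Together with (a), this proves (c) for $Y=Y'\cap T_x$.
\end{proof}

\subsection{Route systems}

Let $K$ be a set of vertices of a digraph, let $\sigma\geq 1$, and let $\Lambda\geq 0$ be an integer. A \DF{route} of $x\in K$ is a path that starts at $x$, has no other vertex in $K$, and ends at a vertex missing at most $2\sigma$ vertices of $K$. A route is said to dominate the vertices that its last vertex dominates. A \DF{$(\sigma,\Lambda)$-system} for $K$ assigns $\Lambda+1$ routes to each $x\in K$, one of which is called its \DF{main route}, subject to the following conditions:
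\begin{enumerate}[label={(S\arabic*)}]
\item No vertex outside $K$ lies on two routes. (A one-vertex route may be repeated.)
\item Each vertex of $K$ is dominated by at least $100\sigma$ main routes.
\end{enumerate}
The system \DF{runs in} a set $W$ if all its routes do.

\begin{proposition}[Pairing]
\label{prop:pairing}
Let a $(\sigma,\Lambda)$-system for $K$ be given, and let $K'\subseteq K$ with $|K\sm K'|\leq\sigma$. Let $P_x$, for $x\in K'$, be pairwise disjoint routes, all but at most $\sigma$ of which are main routes. Then the vertices of these routes induce a digraph with $\lfloor|K'|/2\rfloor$ disjoint cycles.
\end{proposition}
\begin{proof}
Let $G$ be the graph on $K'$ in which distinct vertices $x$ and $z$ are adjacent if $P_x$ dominates $z$ and $P_z$ dominates $x$. It suffices to find a matching of $G$ of size $\lfloor|K'|/2\rfloor$. By (S2), $|K'|\geq 99\sigma$ and every degree in $G$ is at least $98\sigma-1-2\sigma\geq 95\sigma$.

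Call $z\in K'$ \DF{rare} if more than $|K'|/4$ of the routes $P_x$ fail to dominate it. There are at most $8\sigma$ rare vertices, so we can greedily cover them by a matching on at most $16\sigma$ vertices. Each remaining vertex has at most $|K'|/4+3\sigma\leq(|K'|-16\sigma)/2$ non-neighbors, itself included. By Dirac's theorem the remaining graph is Hamiltonian, so the matching can be completed.
\end{proof}

The next lemma uses two frames. A coarse one supplies most of the routes, and a fine one determines how many anchors are lost. It is important that $K$ is fixed before the random set is chosen.

\begin{lemma}
\label{lem:system}
Let $H$ be $q$-out-regular, $0<\eps\leq L^{-2}$, $t_0=\eps^3q$, $\sigma=\eps^2q$, and $L^4\leq t\leq t_0$. Let $(K_0,F_0)$ be a $t_0$-frame without looped anchors. Let $(K_1,F_1)$ be a $t$-frame such that $|K_1\sm K_0|\leq Lt_0$ and at least $q/2$ of its anchors are not looped. Suppose that
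$$p=3(\Lambda+1)L^3\eps+L^3/t\leq 1.$$
Then there is a set $K\subseteq K_1$ with $|K|\geq q-17t$ that has the following property. For every set $S$ of at most $Lt$ vertices, whp a $(\sigma,\Lambda)$-system for $K$ runs in a $p$-random subset of $V(H)\sm(K\cup S)$.
\end{lemma}
\begin{proof}
Write $T^0_x$ and $T^1_x$ for the territories in the two frames, and put $T^0_x=V(H)$ for $x\in K_1\sm K_0$. Choose each anchor that is not looped in $(K_1,F_1)$ with probability $\eps$. By \eqref{eq:chernoff} and Proposition~\ref{prop:territory}(b), we obtain a set $A$ of such anchors with $|A|\geq\eps q/4$ for which
\begin{equation}
\label{eq:sparse}
\mbox{every vertex lies in $T^1_x$ for at most $14\eps t+L$ anchors $x\in A$.}
\end{equation}
A \DF{trial} for $x\in A$ draws an $(L/t)$-random subset $Y$ of $T^1_x$ and, if possible, outputs by a fixed rule an $F_1$-path from $x$ to a $t$-terminal that runs in $Y$. We say that $x$ \DF{serves} $z\in K_1$ if, with probability at least $2/5$, the trial outputs a path whose last vertex dominates $z$. There is an output with probability at least $4/5$ (by Proposition~\ref{prop:territory}(c)), and its last vertex misses at most $3t$ anchors. Hence $x$ serves all but at most $8t$ anchors. Let $K$ be the set of anchors served by at least half of the members of $A$. Then $|K_1\sm K|\leq 16t$, and so $|K|\geq q-17t$.

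Now let $S$ be given, and let $A'=\set{x\in A\cap K}{|T^1_x\cap S|\leq t/(10L)}$. By \eqref{eq:sparse},
$$|A\sm A'|\leq 16t+10L^2(14\eps t+L)\leq|A|/4.$$
Thus each $z\in K$ is served by at least $\eps q/16$ members of $A'$. Take the following pairwise disjoint random sets:
\begin{itemize}
\item for each $x\in K$ and $i\in[0,\Lambda]$, an $(L^2/\sigma)$-random subset $Y_{x,i}$ of $T^0_x\sm(K_1\cup S)$;
\item for each $x\in A'$, an $(L^2/t)$-random subset $Y_x$ of $T^1_x\sm(K_1\cup S)$.
\end{itemize}
At each vertex, the probabilities add up to at most
$$(\Lambda+1)(7+L)t_0L^2/\sigma+(14\eps t+L)L^2/t\leq p.$$
So these sets exist, and it suffices to find whp a system that runs in their union.

No arc of $F_0$ ends in $K_0$, and $|S\cup(K_1\sm K_0)|\leq 2Lt_0\leq\sigma/2$. By Propositions~\ref{prop:territory} and~\ref{prop:random}(b), whp there is, for all $x$ and $i$, an $F_0$-path from $x$ to a $\sigma$-terminal of $(K_0,F_0)$ that runs in $Y_{x,i}$. Its last vertex misses at most $\sigma+2t_0+Lt_0\leq 2\sigma$ vertices of $K$. These paths are therefore routes satisfying (S1).

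For $x\in A'$, the set drawn in a trial meets $S$ with probability at most $1/10$. Comparing $Y_x$ with $L$ independent trials, we see that whp there are at most $L$ routes of $x$ running in $Y_x$ that together dominate every anchor served by $x$. Choose one of them uniformly at random, independently for all $x\in A'$. Let it replace one of the earlier routes of $x$, and make it the main route. For $x\notin A'$, choose the main route arbitrarily. Each $z\in K$ is dominated by at least $\eps q/(16L)$ main routes in expectation, and hence whp by at least $\eps q/(32L)\geq 100\sigma$ of them. This gives (S2).
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}
\label{sect:proof}

We first repeat the statement.

\theoremmain*

\begin{proof}
Suppose that $k$ is sufficiently large and that $D$ is a critical counterexample for $k$. Let $V=V(D)$. By Proposition~\ref{prop:critical}, the results of Section~\ref{sect:frames} apply to $D$ and its subdigraphs. Put
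$$\eps=d^{-1/1200},\quad t_0=\eps^3d,\quad\sigma=\eps^2d,\quad R=L^{5000},\quad\Lambda=R^{10}.$$
Every fixed power of $R$ is $d^{o(1)}$. By Theorem~\ref{thm:stability} with $\tau=\eps^3$, the digraph $D$ has a $t_0$-frame $(K_0,F_0)$ without looped anchors. Call a $t$-frame $(K_1,F_1)$ of $D$ \DF{admissible} if $L^4\leq t\leq t_0$, $|K_1\sm K_0|\leq 80(t_0-t)$, and at least $d/2$ of its anchors are not looped. The frame $(K_0,F_0)$ is admissible.

Given an admissible $t$-frame, let $K$ and $p$ be as in Lemma~\ref{lem:system}, and let $r=d+1-|K|$. Then
$$p\leq d^{-1/1300}+L^3/t\leq 2/L\quad\mbox{and}\quad 1\leq r\leq 18t,$$
where $r\geq 1$ follows from Proposition~\ref{prop:pairing}.

\begin{claim}
\label{claim:halve}
If $r>R$, then $D$ has an admissible $t^+$-frame for some $t^+\leq t/2$.
\end{claim}
\begin{proofclaim}
For each vertex, fix $r-1$ of its out-neighbors outside $K$. Let $W$ be a $p$-random subset of $V\sm K$. Whp a system for $K$ runs in $W$, and $W$ contains at most $2pr+L\leq L^{-600}r-1$ of the fixed out-neighbors of each vertex. Fix such a set $W$. Then $D-(K\cup W)$ has a $q$-out-regular subdigraph $H$, where $q=\lceil(1-L^{-600})r\rceil$.

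By Proposition~\ref{prop:pairing}, $D[K\cup W]$ has $\lfloor|K|/2\rfloor$ disjoint cycles. So $H$ has fewer than $(r+1)/2\leq(1+L^{-576})q/2$ disjoint cycles. By Theorem~\ref{thm:stability} with $\tau=L^{-12}$, it has a $t'$-frame without looped anchors, where $t'=L^{-12}q$. Apply Lemma~\ref{lem:system} to $H$, with this frame in both roles and with $L^{-4}$ and $0$ in place of $\eps$ and $\Lambda$. We obtain a probability $p'\leq 4/L$ and a set $K'\subseteq V(H)$ with
$$r-18t'\leq q-17t'\leq|K'|\leq 2r\leq 36t.$$
Let $K^+=K\cup K'$, $m=\lceil 10t'\rceil$, and $t^+=L^3m$. Then $L^4\leq t^+\leq t/2$ and $|K^+\sm K_0|\leq 80(t_0-t^+)$.

Now take new disjoint random subsets $W_1$ and $W_2$ of $V\sm K^+$ that are $p$-random and $p'$-random, respectively. Whp a system for $K$ runs in $W_1$ (take $S=K'$), and a system for $K'$ runs in $W_2$. By Proposition~\ref{prop:pairing}, they yield
$$\lfloor|K|/2\rfloor+\lfloor|K'|/2\rfloor\geq k-m$$
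disjoint cycles in $D[K^+\cup W_1\cup W_2]$. As the left-hand side is less than $k$, we have $|K^+|\leq d+1$.

Suppose that $D-K^+$ has a subdigraph $Q$ with $\de^+(Q)>t^+$. Then whp $Q-(W_1\cup W_2)$ has minimum out-degree at least $t^+/2\geq 18m$. Theorem~\ref{thm:bucic} provides $m$ further cycles, a contradiction. Hence there is a $t^+$-frame $(K^+,F^+)$ of $D$ (by Proposition~\ref{prop:order}).

Suppose that $2m$ vertices of $K$ are looped in this frame. Give each of them a $(2L^2/t^+)$-random subset of $V\sm K^+$. As $4mL^2/t^+=4/L$, these sets can be taken disjoint from each other and from $W_1\cup W_2$. Whp each set links its anchor to itself, which gives $2m$ disjoint cycles. Since $2m\leq\sigma$, Proposition~\ref{prop:pairing} applies to the rest of $K$. We obtain $2m+(\lfloor|K|/2\rfloor-m)+\lfloor|K'|/2\rfloor\geq k$ disjoint cycles, a contradiction. So at least $|K|-2m\geq d/2$ anchors are not looped, and $(K^+,F^+)$ is admissible.
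\end{proofclaim}

Applying Claim~\ref{claim:halve} repeatedly, we may assume that $1\leq r\leq R$. From now on $K$ is fixed, and anchors are the vertices of $K$.

No subdigraph of $D-K$ has minimum out-degree greater than $40R$. Otherwise it would whp retain minimum out-degree at least $18r$ after the deletion of a $p$-random set, and Theorem~\ref{thm:bucic} and Proposition~\ref{prop:pairing} would give $r+\lfloor|K|/2\rfloor\geq k$ disjoint cycles. So there is a $40R$-frame $(K,F)$ of $D$. All terminals below refer to this frame. Call a vertex \DF{deep} if it is a $100R$-terminal. By \eqref{eq:terminal}, a deep vertex misses at most $200R$ anchors, and a $\sigma$-terminal misses at most $2\sigma$ anchors.

Let $g=R^{12}$. Take disjoint random subsets $W,Y_0,Y_1,\ldots,Y_g$ of $V\sm K$, with probability $p$ for $W$, $1/4$ for $Y_0$, and $1/(4g)$ for each of the others. We fix an outcome with the following properties, all of which hold whp:
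\begin{enumerate}[label={\rm(\Alph*)}]
\item A $(\sigma,\Lambda)$-system $\cR$ for $K$ runs in $W$.
\item Each vertex that is not deep is the tail of at least $2R$ arcs of $F$ ending in $Y_0$.
\item For every $i\in[1,g]$, each vertex that is not a $\sigma$-terminal is the tail of at least $2R$ arcs of $F$ ending in $Y_i$.
\end{enumerate}
Since $r+(|K|-r)/2=k$, Proposition~\ref{prop:pairing} implies the following.
\begin{enumerate}[label={\rm(\Alph*)},start=4]
\item There is no family of $r$ cycles and $|K|-r$ routes, all pairwise disjoint, in which all but at most $\sigma$ of the routes are main routes of $\cR$.
\end{enumerate}

A subdigraph \DF{touches} a route if the two share a vertex outside $K$. A path is \DF{anchored} if its first vertex is its only anchor. An anchored path is \DF{lean} if it touches at most $R+3$ routes of $\cR$. A \DF{fan} with root $v\notin K$ is the union of $R^3$ anchored paths that end at $v$ and are otherwise disjoint. Let $Z$ be the set of roots of those fans that touch at most $4R^8$ routes of $\cR$. For $v\notin K$, let $I(v)$ be the set of anchors from which $v$ can be reached by a lean path avoiding $Z$.

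\begin{claim}
\label{claim:fans}
We have $|Z|<r$, and $|I(v)|<2R^7$ for every $v\notin K$.
\end{claim}
\begin{proofclaim}
Suppose not. We first find in-trees $B_1,\ldots,B_j$ with distinct roots $h_1,\ldots,h_j\notin K$ such that each $B_i$ contains at least $R^3$ anchors and no arc ending in $K$, the trees together touch at most $4R^9$ routes of $\cR$, and one of the following holds:
\begin{enumerate}[label=(\roman*)]
\item $j=r$ and every $B_i$ is a fan;
\item $j=2r$ and the trees are pairwise disjoint.
\end{enumerate}
If $|Z|\geq r$, the definition of $Z$ gives (i). Otherwise there are $2R^7$ lean paths from distinct anchors to one vertex $v$, all avoiding $Z$. Their union contains an in-tree $B$ with root $v$ whose leaves are these anchors. It touches at most $4R^8$ routes and avoids $Z$, so each of its vertices has fewer than $R^3$ in-neighbors in $B$. Repeatedly choose a vertex farthest from $v$ whose current subtree contains at least $R^3$ anchors, and cut off this subtree. Each subtree so obtained has fewer than $R^6$ anchors, so we obtain $2r$ of them. This gives (ii).

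Any set of fewer than $j$ vertices avoids some $h_i$. By (B), it also avoids some $F$-path from $h_i$ to a deep vertex that runs in $Y_0$. By Menger's theorem, there are therefore disjoint paths $P_1,\ldots,P_j$ running in $Y_0$, where $P_i$ leads from $h_i$ to a deep vertex $u_i$. Call an anchor \DF{good} if all of $u_1,\ldots,u_j$ dominate it. At most $400R^2$ anchors are not good, so each $B_i$ contains at least $r$ good anchors.

Let $G$ be the union of all $B_i$ and $P_i$. We show that no set $S$ of fewer than $r$ vertices separates the good anchors from $\{u_1,\ldots,u_j\}$ in $G$. In case (i), $S$ avoids some $P_i$, and in particular $h_i$. Then $S$ also avoids a path of the fan $B_i$ that starts at a good anchor. In case (ii), $S$ meets fewer than $r$ trees and fewer than $r$ paths $P_i$, so it avoids $B_i\cup P_i$ for some $i$.

By Menger's theorem, $G$ has $r$ disjoint paths from good anchors to $\{u_1,\ldots,u_j\}$. They close up to $r$ disjoint cycles, each containing exactly one anchor. These cycles touch at most $4R^9<\min\{\Lambda,\sigma\}$ routes of $\cR$. So every other anchor has an untouched route, and with at most $\sigma$ exceptions we can take its main route. This contradicts (D).
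\end{proofclaim}

Let $\cR'$ consist of the routes of $\cR$ that avoid $Z$. By (S1), fewer than $r$ routes are discarded, so an anchored path touching at most three routes of $\cR'$ is lean. By (B), we can fix for each $Q\in\cR'$ an $F$-path $Q^+$ that starts at the last vertex of $Q$, runs in $Y_0\sm Z$, and ends at a deep vertex $u_Q$.

For an anchor $x$, let $G_x$ consist of $x$ and all anchors having a route $Q\in\cR'$ such that $u_Q$ misses $x$. Each anchor belongs to at most $1+200R(\Lambda+1)\leq g/2$ of the sets $G_x$. Hence the set
$$X=\set{x\in K}{|G_x|\leq g}$$
contains at least half of the anchors. The next claim is the step that uses the exact value of the out-degree.

\begin{claim}
\label{claim:gadget}
For every $x\in X$, there is a subdigraph $\Gamma_x$ of $D$ that is the disjoint union of a cycle and $|G_x|-1$ routes and has the following properties.
\begin{enumerate}
\item $\Gamma_x$ contains no anchor outside $G_x$, and it touches at most one route of $\cR'$ that starts outside $G_x$.
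\item Every vertex of $\Gamma_x-K$ can be reached from $G_x$ by an anchored path that avoids $Z$ and touches at most two routes of $\cR'$.
\item There is a set $E_x\subseteq V\sm K$ of at most $R^{23}$ vertices that can be reached from every vertex of $\Gamma_x-K$ by a path in $D-(K\cup Z)$ touching at most one route of $\cR'$.
\end{enumerate}
\end{claim}
\begin{proofclaim}
Assign to the anchors $z\in G_x$ distinct sets $Y(z)$ from among $Y_1,\ldots,Y_g$. A \DF{$z$-path} is an $F$-path from $z$ that runs in $Y(z)\sm Z$ and whose last vertex is its only $\sigma$-terminal. It is a route of $z$ that touches no route of $\cR$, and such paths for distinct anchors are disjoint. By (C) and Claim~\ref{claim:fans}, $z$-paths can be built greedily. In fact,
\begin{equation}
\label{eq:avoid}
\mbox{an initial segment of a $z$-path avoiding a vertex $b$ extends to a $z$-path avoiding $b$.}
\end{equation}
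Fix an $x$-path $P_0$. Let $P$ be a longest anchored path such that
\begin{itemize}
\item $P$ starts with $P_0$ and avoids $Z$,
\item $P$ touches no route of $\cR'$ that starts outside $G_x$, and
\item for each $z\in G_x\sm\{x\}$, some $z$-path $P_z$ is disjoint from $P$.
\end{itemize}
The path $P_0$ satisfies these conditions, so $P$ exists. Let $v$ be its last vertex.

\smallskip
{\bf Case 1:} {\it $v$ dominates a vertex of $P$.}

Then $D[V(P)]$ contains a cycle. Let $\Gamma_x$ consist of this cycle and the paths $P_z$.

\smallskip
{\bf Case 2:} {\it $v$ dominates a vertex $b\notin K$ of a route $Q\in\cR'$ that starts outside $G_x$.}

By the definition of $G_x$, the vertex $u_Q$ dominates $x$. Follow $P$, the arc $vb$, the rest of $Q$, the path $Q^+$, and the arc $u_Qx$. This closed walk contains a cycle. It is disjoint from the paths $P_z$, since its vertices outside $P$ lie in $W\cup Y_0$. Let $\Gamma_x$ consist of this cycle and the paths $P_z$.

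\smallskip
{\bf Case 3:} {\it Neither of the previous cases holds.}

Let $b\notin K\cup Z$ be an out-neighbor of $v$. Since $b$ cannot be appended to $P$, there is an anchor $z\in G_x\sm\{x\}$ such that every $z$-path disjoint from $P$ contains $b$. We then say that $b$ \DF{blocks} $z$. Let $c$ be the number of blocked anchors. We claim that, for some $z\in G_x\sm\{x\}$,
\begin{equation}
\label{eq:cross}
\mbox{some $z$-path $P'$ contains an out-neighbor $a$ of $v$ and first meets $P$ after $a$.}
\end{equation}
Suppose first that $v$ dominates an anchor $z$ that is blocked by some $b$. By \eqref{eq:avoid}, there is a $z$-path $P'$ avoiding $b$. It must meet $P$, so \eqref{eq:cross} holds with $a=z$.

Otherwise $v$ misses all $c$ blocked anchors, and it misses $x$ because Case~1 does not hold. So the number of its out-neighbors outside $K\cup Z$ is at least
$$d-(|K|-c-1)-(r-1)=c+1.$$
Two of them, say $a$ and $b$, block the same anchor $z$. Both lie on $P_z$, and we may assume that $a$ precedes $b$. By \eqref{eq:avoid}, the segment of $P_z$ from $z$ to $a$ extends to a $z$-path $P'$ avoiding $b$. This path meets $P$, and does so only after $a$. This proves \eqref{eq:cross}.

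Follow $P'$ from $a$ until it meets $P$, then follow $P$ to $v$, and return to $a$. This is a cycle. It joins $P$ at a vertex of $Y(z)$, and hence after $P_0$. So it is disjoint from $P_0$, and also from the paths $P_{z'}$ with $z'\in G_x\sm\{x,z\}$. Let $\Gamma_x$ consist of this cycle and these $|G_x|-1$ routes.

\smallskip
Statement (a) holds in each case. Moreover, $\Gamma_x$ lies in the union of $P$, at most $g$ paths that are $z$-paths for anchors $z\in G_x$, and, in Case~2, the rest of $Q$ followed by $Q^+$.

Statement (b) is clear for the vertices of the $z$-paths. For a vertex $u\neq x$ of $P$, consider the last vertex of $P-x$, up to and including $u$, that lies on a route of $\cR'$. This route starts in $G_x$. Follow it to that vertex and then follow $P$ to $u$. If there is no such vertex, follow $P$ from $x$. The resulting walk touches at most one route of $\cR'$. In Case~2, continuing from $v$ along $Q$ and $Q^+$ touches one more. This proves (b).

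For (c), let $E_x$ consist of the last vertices of the following paths, omitting anchors: $P$, the $z$-paths used, the routes of $\cR'$ starting in $G_x$, and, in Case~2, $Q^+$. Then $|E_x|\leq 2+g+g(\Lambda+1)\leq R^{23}$. From a vertex of $P-x$, follow $P$ until it ends or meets a route of $\cR'$; in the latter event, follow that route to its end. From any other vertex, follow its $z$-path, or $Q$ and $Q^+$. This proves (c).
\end{proofclaim}

We say that $x,x'\in X$ \DF{conflict} if $G_x\cup V(\Gamma_x)$ and $G_{x'}\cup V(\Gamma_{x'})$ intersect.

\begin{claim}
\label{claim:conflict}
Every $x\in X$ conflicts with at most $3R^{42}$ members of $X$.
\end{claim}
\begin{proofclaim}
Suppose that $x$ conflicts with $x'$. If the two sets share an anchor, then $G_{x'}$ meets $G_x$ (by Claim~\ref{claim:gadget}(a)). If they share another vertex, combine Claim~\ref{claim:gadget}(b) for $x'$ with Claim~\ref{claim:gadget}(c) for $x$. We obtain an anchored path from $G_{x'}$ to $E_x$ that avoids $Z$ and touches at most three routes of $\cR'$, and is therefore lean. In both cases $G_{x'}$ meets the set $G_x\cup\bigcup_{u\in E_x}I(u)$. By Claim~\ref{claim:fans}, this set has at most $3R^{30}$ elements. Each of them belongs to $G_{x'}$ for at most $R^{12}$ anchors $x'$.
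\end{proofclaim}

As $|X|\geq|K|/2>3R^{43}$, we can greedily choose $x_1,\ldots,x_r\in X$ no two of which conflict. The digraphs $\Gamma_{x_i}$ provide $r$ disjoint cycles, together with routes for all but $r$ of the anchors in $G_{x_1}\cup\cdots\cup G_{x_r}$. By Claim~\ref{claim:gadget}(a), they touch at most $r$ routes of $\cR'$ belonging to other anchors. So each of the other anchors has an untouched route in $\cR'$, and we choose its main route whenever possible. At most $r(g+2)\leq\sigma$ of the resulting $|K|-r$ routes are not main routes. This contradicts (D), and the theorem is proved.
\end{proof}

\section{Concluding Remarks}
\label{sect:concluding}

Theorem~\ref{thm:main} determines $f(k)$ for all but finitely many $k$. Since $f$ is nondecreasing, it also gives $f(k)\leq 2k+C$ for all $k$, with an absolute constant $C$. The theorem does not settle the Bermond--Thomassen conjecture for $4\leq k<k_0$. The constant $k_0$ is effective but enormous, because the proof needs a high power of $\ln k$ to be smaller than a small power of $k$. No attempt was made to optimize the exponents.

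The proof assumes nothing about the conjecture for small $k$. This matters, since $D-K$ is only known to have minimum out-degree $r-1$ and could itself be a small counterexample. Claims~\ref{claim:fans} and~\ref{claim:gadget} avoid the need for $r/2$ disjoint cycles in $D-K$. Either $r$ vertices are roots of fans, and we get $r$ cycles through one anchor each, or fewer than $r$ vertices separate the problem into many local ones. Each local problem then has to supply just one cycle. Both alternatives need far more anchors than missing cycles, so small values of $k$ seem to require a different idea.

\end{document}
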